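\documentclass[reqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
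\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
\newcommand{\Kn}{\mathrm{K}_{\mathrm{num}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Sd}{\Stab^{\dagger}}

\begin{document}

\title{Geometric Stability Conditions and Orlov's Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension Orlov's semiorthogonal decompositions arise by degenerating geometric stability conditions. The large volume stability conditions of a smooth complex projective variety $X$ lie in one connected component $\Sd(X)$ of its stability manifold. We prove that if $X$ is a projective bundle or a blowup along a smooth center, then $\Sd(X)$ is the component obtained by gluing the corresponding components of the base and the center. We obtain similar results for all linear contractions to smooth varieties and for a class of standard flips containing all flips of smooth fourfolds.
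\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Birational geometry is reflected in derived categories through semiorthogonal decompositions. The two basic examples are due to Orlov \cite{Orl}. If $f:X\to Y$ is the projectivization of a vector bundle of rank $n+1$ on a smooth projective variety, then
\begin{equation}\label{E:bundle}
\Db(X)=\langle f^*\Db(Y)\otimes\cO(-n),\ldots,f^*\Db(Y)\otimes\cO(-1),f^*\Db(Y)\rangle.
\end{equation}
If instead $f$ is the blowup of a smooth subvariety $S\subset Y$ of codimension $n+1$, then
\begin{equation}\label{E:blowup}
\Db(X)=\langle \Db(S)_{-n},\ldots,\Db(S)_{-1},f^*\Db(Y)\rangle,
\end{equation}
where $\Db(S)_{-k}$ is obtained by pulling back to the exceptional divisor, twisting by $\cO(-k)$, and pushing forward to $X$.

A Bridgeland stability condition \cite{Bri} plays the role of a complexified K\"ahler class, and one expects such decompositions to appear when the K\"ahler class is pushed through a wall of the ample cone. The noncommutative minimal model program of Halpern-Leistner \cite{HL} makes this precise. Certain unbounded paths in the stability manifold $\Stab(X)$, called quasi-convergent, determine semiorthogonal decompositions together with stability conditions on the factors. It is conjectured that every contraction has a canonical class of such paths, which gives \eqref{E:bundle} and \eqref{E:blowup} in the cases above. The spaces $\cA_n$ of multiscaled lines studied by Robotis \cite{Rob} were introduced to model the limits of these paths, and they underlie the partial compactification of $\Stab(X)/\bC$ in \cite{HLR}.

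It is not hard to produce \emph{some} path giving a prescribed decomposition. One glues stability conditions on the factors, following Collins and Polishchuk \cite{CP}, and pulls their phases apart \cite{HLJR}. However, gluing gives no information about where in $\Stab(X)$ the result lies. This is a real issue: different full exceptional collections can give different connected components of $\Stab(X)$ \cite{Nor}; see also \cite{OY}. On the other hand, Li \cite{Li26} has recently constructed stability conditions near the large volume limit of every polarized smooth projective variety. These are \emph{geometric}, meaning that all skyscraper sheaves are stable of the same phase. This leads to the following question.

\begin{quest}
Can \eqref{E:bundle} and \eqref{E:blowup} be reached by a path in $\Stab(X)$ starting at large volume? If so, can the resulting stability conditions on $Y$ and $S$ be taken at large volume again, so that the process can be repeated?
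\end{quest}

We show that the answer to both parts is yes. First we need to know that ``large volume'' singles out one component.

\begin{thm*}[\ref{T:component}]
For every smooth projective variety $X$, the large volume stability conditions of all projective embeddings of $X$ lie in a single connected component $\Sd(X)$ of $\Stab(X)$. It is preserved by automorphisms and by tensoring with line bundles.
\end{thm*}

Given a decomposition $\cC=\langle\cC_1,\ldots,\cC_r\rangle$ and connected components $\Sigma_j\subset\Stab(\cC_j)$, all stability conditions glued from points of the $\Sigma_j$ lie in one component $\langle\Sigma_1,\ldots,\Sigma_r\rangle$ of $\Stab(\cC)$; see \S2.2. We call $f:X\to Y$ a \emph{linear contraction} if $Rf_*\cO_X=\cO_Y$ and there is an $f$-very ample line bundle $L$ with $R^mf_*L^{-l}=0$ for all $m\ge l\ge1$. Besides projective bundles and blowups, examples include the Abel--Jacobi maps of a genus $g$ curve in degree at least $g$. Our main result is the following.

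\begin{thm*}[\ref{T:main}]
Let $f:X\to Y$ be a linear contraction of smooth projective varieties.
\begin{enumerate}
\item The category $\ker f_*$ admits stability conditions, and $\Sd(X)=\langle\Sigma,\Sd(Y)\rangle$ for a component $\Sigma$ of $\Stab(\ker f_*)$.
\item If $f$ is a projective bundle, then $\Sd(X)=\langle\Sd(Y),\ldots,\Sd(Y)\rangle$ with respect to \eqref{E:bundle}.
\item If $f$ is the blowup of a smooth subvariety $S$, then with respect to \eqref{E:blowup}
\[
\Sd(X)=\langle\Sd(S),\ldots,\Sd(S),\Sd(Y)\rangle.
\]
\end{enumerate}
\end{thm*}

In Theorem \ref{T:flip} we prove the analogue of (1) for standard flips which replace a family of projective spaces by a family of lines, provided that some line bundle has degree one on the contracted projective spaces. This covers every flip of a smooth projective fourfold. Thus in each of these cases there is a quasi-convergent path which starts at a geometric stability condition and produces the expected decomposition.

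The theorem can be iterated. It follows that each variety in a sequence of smooth blowdowns of $X$ parametrizes the stable objects with the class of a point for some stability condition in $\Sd(X)$ (Corollary \ref{C:toda}). For such sequences this answers, in all dimensions, Toda's question of whether the minimal model program is realized by varying a stability condition \cite{Tod13,Tod14}. It also follows that on $\cA_n$, on $\overline{M}_{0,n}$, and on every rational surface, the large volume stability conditions can be deformed to ones glued from a full exceptional collection (Corollary \ref{C:wonderful}).

The proof has three parts. In \S3 we construct stability conditions on $\bP^M\times\bP^N$ which stay at large volume on the first factor, while on the second they travel from large volume to the neighborhood of Beilinson's quiver. Along the whole path, twisting by $\cO(0,1)$ raises phases by strictly less than $1$. In \S4 we show that, because of this inequality, the entire path restricts to the graph of a linear contraction. At its end $f_*$ nearly preserves phases, much as it is exact for perverse coherent sheaves \cite{BriF}. For a blowup this stability condition is still far from a glued one. In \S5 we close the gap by making $\Db(Y)$ very heavy and rotating it, using slicings obtained by recollement as a guide.

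\subsection*{Connections to the noncommutative minimal model program}

Consider the decompositions of $\Db(X)$ along which points of $\Sd(X)$ can be glued. This is a canonical class of decompositions. It is closed under mutation (Corollary \ref{C:mutation}), and by Theorem \ref{T:main} it has, for linear contractions, the refinement property asked for in part (D) of the conjecture in \cite{HL}. Two further predictions of \cite{HL} are \emph{not} proved here: that the paths can be chosen to solve the quantum differential equation, and that there is a distinguished decomposition which is unique up to mutation.

Paths from the geometric region to glued regions have been studied for curves in \cite{HL}, for blowups of surfaces by Karube \cite{Kar}, and for several Fano varieties by Karube, Robotis and Zuliani \cite{KRZ}; see also \cite{RV} for surfaces. Toda answered his question for surfaces in \cite{Tod14}. To our knowledge there was no result for general blowups or projective bundles in higher dimension. The component attached to a fixed ample class $H$ was introduced in \cite{LLL}, with respect to a lattice depending on $H$.

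We use several ideas from earlier work. Descending from $(\bP^1)^N$ to $\bP^N$ and restricting to subvarieties, by means of Polishchuk's theorem \cite{Pol}, is Li's method \cite{Li26}; see \cite{Che} for another treatment of $\bP^N$. Parametrizing central charges by polynomials with a condition on their roots also goes back to Li, whose conjectures in \cite{Li25} predict the stability conditions on $\bP^N$ used in \S3. Products with curves were first constructed by Liu \cite{Liu}, and the summation by parts in Lemma \ref{L:abel} is in the spirit of his quadratic inequality. It was observed in \cite{LLL} that Li's family on $(\bP^1)^N$ enters a quiver region, and we take that region as our starting point. Subcategories of very small mass are studied in \cite{BPPW,HLR}.

\subsection*{Notation}
We work over $\bC$, varieties are irreducible, and functors between derived categories are derived. We write $\bH$ for the open upper half plane and $\bD=\bP^1\setminus\bH$ for the complementary closed disc. The letters $C$ and $c$ denote positive constants.

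\section{Preliminaries on stability conditions}

\subsection{Amplitude}

Throughout, $\cC$ is an admissible subcategory of $\Db(X)$ for a smooth projective variety $X$, and $\Kn(\cC)$ is its numerical Grothendieck group, with a fixed norm. A stability condition $\sigma=(Z,\cP)$ consists of a slicing $\cP$ and a compatible central charge $Z:\Kn(\cC)\to\bC$. The mass $m_\sigma(E)$ is the sum of $|Z|$ over the Harder--Narasimhan (HN) factors of $E$. We always require the \emph{mass-Hom bound} of \cite{HLR}: for every $G\in\cC$ there is a constant $C_G$ with
\[
\hom(G,E):=\sum_j\dim\Hom(G,E[j])\le C_G\,m_\sigma(E)\quad\text{for all }E\in\cC.
\]
The class of $E$ is determined by finitely many numbers $\chi(G,E)$. Hence the bound implies the support property $\|E\|\le C\,m_\sigma(E)$, as observed by Y.~Cheng. We write $\Stab(\cC)$ for the set of such $\sigma$, and $\Stab(X)$ when $\cC=\Db(X)$. By \cite[Prop.~8.1]{Bri} it is a union of connected components of the usual numerical stability manifold.

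The space $\Stab(\cC)$ is Hausdorff and $\sigma\mapsto Z$ is a local homeomorphism. So a lift of a connected family of central charges is determined by one of its values. Moreover, if all paths in a continuous family lift, with continuously varying starting points, then the lifts vary continuously. For a fixed object, semistability is closed and stability is open; see \cite[Prop.~3.3]{BM}. The group $\bC$ acts on $\Stab(\cC)$, with $z$ multiplying $Z$ by $e^z$. We write $\sigma\langle t\rangle$ for $(i\pi t)\cdot\sigma$, in which all phases are raised by $t$.

\begin{defn}
An exact functor $\Phi:(\cC,\cP)\to(\cC',\cQ)$ between categories with slicings has \emph{amplitude in} $[\alpha,\beta]$ if $\Phi\cP(\phi)\subset\cQ[\phi+\alpha,\phi+\beta]$ for all $\phi$. Amplitude $\ge\alpha$ and amplitude $\le\beta$ are defined similarly. When $\Phi$ is the identity we write $\cQ-\cP\in[\alpha,\beta]$. We use the same notation for stability conditions.
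\end{defn}

Amplitudes add under composition. By Hom vanishing, a functor has amplitude $\le\beta$ if and only if its left adjoint has amplitude $\ge-\beta$. In particular, $\cQ-\cP\in[\alpha,\beta]$ is equivalent to $\cP-\cQ\in[-\beta,-\alpha]$. Bridgeland's distance $d(\cP,\cQ)$ is the least $\delta$ with $\cQ-\cP\in[-\delta,\delta]$. For stability conditions, $d$ always means the distance between the slicings.

\begin{lem}\label{L:bounded}
Let $\sigma\in\Stab(\cC)$ and $\sigma'\in\Stab(\cC')$. Every exact $\bC$-linear functor $\Phi:\cC\to\cC'$ has bounded amplitude and satisfies $m_{\sigma'}(\Phi E)\le C\,m_\sigma(E)$.
\end{lem}

\begin{proof}
Let $G$ be a classical generator of $\Db(X)$. The diagonal lies in the thick subcategory generated by $G^\vee\boxtimes G$. So every $E$ is a summand of an iterated extension of a fixed finite list of shifts of $\RHom(G,E)\otimes G$. Let $G'\in\cC$ be the image of $G$ under the left adjoint of the inclusion. For $E\in\cC$, the object $\Phi E$ is then built in the same way from $\RHom(G',E)\otimes\Phi G'$. Mass is subadditive in triangles \cite[Prop.~3.3]{Ike}, which gives the inequality. If $E\in\cP(\phi)$ and $\Hom(G',E[j])\ne0$, then $\phi^-(G')\le\phi+j\le\phi^+(\mathsf{S}G')$, where $\mathsf{S}$ is the Serre functor of $\cC$. This bounds the amplitude.
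\end{proof}

\subsection{Gluing}

Let $\cC=\langle\cC_1,\ldots,\cC_r\rangle$ be a semiorthogonal decomposition. We call a tuple of stability conditions $\sigma_j=(Z_j,\cP_j)\in\Stab(\cC_j)$ \emph{gluable} if
\[
\Hom(\cP_j(\phi),\cP_k(\psi))=0\quad\text{whenever } j<k\text{ and }\psi<\phi+1.
\]
The following is a simple case of the construction in \cite{CP}.

\begin{lem}\label{L:gluing}
For a gluable tuple, let $\cP(\phi)$ be the extension closure of the $\cP_j(\phi)$. Then $(\bigoplus Z_j,\cP)\in\Stab(\cC)$. It depends continuously on the tuple, and the inclusions $\cC_j\to\cC$ and projections $\cC\to\cC_j$ have amplitude $0$.
\end{lem}

\begin{proof}
Hom vanishing is clear. Filter an object by its components, starting with the one in $\cC_r$, and refine by their HN filtrations. Suppose a factor $F\in\cP_k(\psi)$ is immediately followed by $G\in\cP_j(\phi)$ with $j<k$ and $\psi<\phi$. Then $\Hom(G,F[1])=0$, so the two can be exchanged. Finitely many exchanges put the phases in non-increasing order, which gives an HN filtration. The mass of an object is thus the sum of the masses of its components, and the mass-Hom bound follows. The remaining claims are immediate from the definition of $\cP$.
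\end{proof}

For any tuple, $(\sigma_1\langle t\rangle,\sigma_2\langle2t\rangle,\ldots,\sigma_r\langle rt\rangle)$ is gluable for all $t\ge t_0$. Indeed, apply Lemma \ref{L:bounded} to the right adjoint of $\cC_j\to\cC$, restricted to $\cC_k$. The constant $t_0$ can be chosen locally uniformly in the tuple, and for a gluable tuple we may take $t_0=0$. Consequently, given connected components $\Sigma_j\subset\Stab(\cC_j)$, all gluable tuples in $\prod\Sigma_j$ glue to points of one component of $\Stab(\cC)$.

\begin{defn}
We denote this component by $\langle\Sigma_1,\ldots,\Sigma_r\rangle$.
\end{defn}

The operation is associative, because the gluing in Lemma \ref{L:gluing} is. Along the path obtained by gluing the $\sigma_j\langle jt\rangle$, every HN filtration is eventually constant, and the eventually semistable objects are those of the $\sigma_j$. This path is quasi-convergent and recovers the decomposition and the $\sigma_j$; see \cite{HL,HLJR}.

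\subsection{Inducing stability conditions}

\begin{lem}\label{L:induce}
Let $g:X'\to X$ be a finite morphism of smooth projective varieties.
\begin{enumerate}
\item Suppose $g$ is a closed embedding, $\sigma=(Z,\cP)\in\Stab(X)$, and $-\otimes g_*\cO_{X'}$ has amplitude $\ge0$. Then $Z\circ g_*$ and the categories $\{E:g_*E\in\cP(\phi)\}$ define a point $\sigma|_{X'}\in\Stab(X')$.
\item Suppose $g$ is surjective, $\sigma=(Z,\cP)\in\Stab(X')$, and $g^*g_*$ has amplitude $\le0$. Then $Z\circ g^*$ and the categories $\{E:g^*E\in\cP(\phi)\}$ define a point of $\Stab(X)$.
\end{enumerate}
Both constructions are continuous in $\sigma$.
\end{lem}

\begin{proof}
That these are slicings is Polishchuk's theorem \cite[Thm.~2.1.2, Cor.~2.2.2]{Pol}; see \cite[\S3]{Li26} for (2). The functors $g_*$ and $g^*$ respectively preserve HN filtrations, so they preserve mass, and continuity follows. For the mass-Hom bound in (1), use that $\hom(g^*G,E)=\hom(G,g_*E)$ and that the $g^*G$ generate $\Db(X')$. In (2), $E$ is a summand of $g_*g^*E$, so $\hom(G,E)\le\hom(g^*G,g^*E)$.
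\end{proof}

Under the hypothesis of (1) we say that $\sigma$ \emph{restricts} to $X'$.

\section{Stability conditions from polynomials}

This section relies on four elementary lemmas about deformations, which are proved in Appendix \ref{S:appendix}.

\subsection{Products of projective lines}

A polynomial in $x_1,\ldots,x_N$ is \emph{multi-affine} if it has degree at most one in each variable. We regard it as a section of $\cO(1,\ldots,1)$, so that it makes sense to set $x_j=\infty$. Let $\cS_N$ be the set of multi-affine polynomials which have no zero on $\bD^N$ and in which $x_1\cdots x_N$ has coefficient $1$. For instance, $\cS_1=\{x-\tau:\tau\in\bH\}$. The set $\cS_N$ is connected: for $s\in[0,\infty]$, the polynomials $(1+s)^{-N}p((1+s)x_1-is,\ldots,(1+s)x_N-is)$ join $p$ to $\prod(x_j-i)$.

Singling out one variable, any $p\in\cS_N$ can be written as
\begin{equation}\label{E:uw}
p=ux_j+v=u\cdot(x_j+w),\qquad u\in\cS_{N-1},\qquad \Im w<0\text{ on }\bD^{N-1}.
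\end{equation}
Let $\pi\theta_p$ be the continuous branch of $\arg p$ on $\bR^N$ which tends to $0$ as all $x_j\to+\infty$.

\begin{lem}\label{L:average}
Let $q\mapsto Z_q$ be a linear map from multi-affine polynomials to central charges on $\cC$. Suppose that its restriction to $\cS_N$ lifts to a continuous family $\sigma_p\in\Stab(\cC)$. For a $\sigma_p$-semistable object $E$, put $\ell_E(q)=Z_q(E)/Z_p(E)$.
\begin{enumerate}
\item There is a probability measure $\mu$ on $\bD^N$ with $\ell_E(q)=\int(q/p)\,d\mu$ for all $q$.
\item Suppose $\ell_E(q)=(q/p)(k)$ for all $q$, where $k\in\bR^N$ or $k=(\infty,\ldots,\infty)$. If $E$ is an iterated extension of semistable objects $E_l$ of the same phase, then $\ell_{E_l}=\ell_E$ for all $l$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose $|q/p-z|\le r$ on $\bD^N$. For $|\lambda|<1/r$ the polynomial $p+\lambda(q-zp)$ is a nonzero multiple of an element of $\cS_N$. Using the $\bC$-action, this pencil lifts to $\Stab(\cC)$, so $|\ell_E(q)-z|\le r$ by Lemma \ref{L:disc}(2). Hence $\ell_E(q)$ lies in the convex hull of $(q/p)(\bD^N)$ for every $q$. By separation of convex sets, $\ell_E$ lies in the convex hull of the compact set of functionals $q\mapsto(q/p)(x)$, $x\in\bD^N$.

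(2) If $k\in\bR^N$, put $q_j=-(x_j-k_j)\cdot p|_{x_j=k_j}$. In the notation of \eqref{E:uw}, we have $-p/q_j=(k_j+w)^{-1}+(x_j-k_j)^{-1}$. If $k=(\infty,\ldots,\infty)$, put $q_j=u$, so that $q_j/p=(x_j+w)^{-1}$. In either case $\Im(q_j/p)\ge0$ on $\bD^N$, with equality exactly where $x_j=k_j$. Now $\ell_E(q_j)=0$, and $\ell_E$ is a convex combination of the $\ell_{E_l}$ with positive weights. So the measure of each $E_l$ is supported at $k$.
\end{proof}

Let $Y$ be a smooth projective variety and $Z$ a central charge on $Y$. A multi-affine polynomial $p$ determines a central charge $Z\boxtimes p$ on $Y\times(\bP^1)^N$ by the rule $(Z\boxtimes p)(F\boxtimes\cO(k))=Z(F)p(k)$ for $k\in\bZ^N$.

\begin{prop}\label{P:product}
There are continuous maps $\Stab(Y)\times\cS_N\to\Stab(Y\times(\bP^1)^N)$, written $(\sigma,p)\mapsto\sigma\boxtimes p$, which lift $(Z,p)\mapsto Z\boxtimes p$ and have the following properties for all $k\in\bZ^N$.
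\begin{enumerate}
\item They are equivariant for permutations of the variables. For polynomials in disjoint sets of variables, $(\sigma\boxtimes q)\boxtimes p=\sigma\boxtimes(qp)$.
\item If $F$ is $\sigma$-semistable of phase $\phi$, then $F\boxtimes\cO(k)$ is semistable of phase $\phi+\theta_p(k)$.
\item The functor $-\otimes\cO(k)$ carries $\sigma\boxtimes p(x+k)$ to $\sigma\boxtimes p$.
\item If $p(x+k)/p(x)$ has argument in $[\pi\alpha,\pi\beta]$ on $\bD^N$, where $\alpha\le0\le\beta$ and $\beta-\alpha<1$, then $-\otimes\cO(k)$ has amplitude in $[\alpha,\beta]$ for $\sigma\boxtimes p$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1:} Products of linear polynomials.

Consider the decomposition of $\Db(Y\times\bP^1)$ given by the functors $F\mapsto F\boxtimes\cO(-1)[1]$ and $G\mapsto G\boxtimes\cO$. Equip both factors with $\sigma$, with its central charge halved. This pair is gluable, and the glued stability condition has central charge $Z\boxtimes(x+\frac12)$. A semistable object has components $F,G$ of the same phase, and $Z\boxtimes(x-\tau)$ takes on it the value $(1+\tau)Z(F)-\tau Z(G)$. This is nonzero for $\tau$ in the set $\Omega=(\bC\setminus\bR)\cup(-1,0)$. Now $\Omega$ is the union of the open discs whose boundary passes through $-1$ and $0$, and these all contain $-\frac12$. So Lemma \ref{L:disc}(1) gives a lift $\sigma\boxtimes(x-\tau)$ for $\tau\in\Omega$, continuous in $(\sigma,\tau)$.

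Iterating, we obtain $\sigma\boxtimes\prod(x_j-\tau_j)$ for $\tau\in\Omega^N$. At $\tau=(-\frac12,\ldots,-\frac12)$, the slice of phase $\phi$ is the extension closure of the objects
\begin{equation}\label{E:generators}
F\boxtimes\cO(k)[-\textstyle\sum k_j],\qquad F\in\cP(\phi),\quad k\in\{-1,0\}^N.
\end{equation}
This point is invariant under permutations, so the whole family is equivariant.

\textbf{Step 2:} Extension to $\cS_N$.

We use induction on $N$. Write $p=ux+v$ as in \eqref{E:uw}, with $x=x_N$, and choose $c_0,C$ such that $\Im w\le-c_0$ and $|w|\le C$ on $\bD^{N-1}$. For $a>0$, let $\sigma_a=(\sigma\boxtimes u)\boxtimes(x-ia)$, with central charge $Z_a$. Fix $a>C^2/4c_0$. There is then $c\in(0,1)$ with
\begin{equation}\label{E:trig}
\sin^2\gamma+a^{-1}(c_0\cos^2\gamma-C|\sin\gamma|\cos\gamma)\ge c\quad\text{for all }\gamma.
\end{equation}
We claim that $\Re((Z\boxtimes p)/Z_a)\ge c$ on $\sigma_a$-semistable objects.

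Let $E$ be such an object. After rotating $\sigma$, we may assume that $E$ has phase $0$. Take $a'>a$ and put $\kappa=a/a'$. The function $(x-ia)/(x-ia')$ maps $\bD$ to the disc with diameter $[\kappa,1]$. By Lemma \ref{L:average}(1) in the variable $x$, we have $\Re(Z_a/Z_{a'})\ge\kappa$ on $\sigma_{a'}$-semistable objects. Hence $d(\sigma_a,\sigma_{a'})<\frac12$ by Lemma \ref{L:segment}(1). Let $F_l$ be the HN factors of $E$ for $\sigma_{a'}$, and write $Z_{a'}(F_l)=m_le^{i\gamma_l}$ with $|\gamma_l|<\pi/2$. Lemma \ref{L:abel} gives
\begin{equation}\label{E:abelapplied}
\kappa\sum_l\frac{m_l}{\cos\gamma_l}\le Z_a(E).
\end{equation}
Put $V=Z\boxtimes(v\cdot(x-ia'))$. Lemma \ref{L:average}(1), applied to the family $u'\mapsto(\sigma\boxtimes u')\boxtimes(x-ia')$ on $\cS_{N-1}$, shows that $V(F_l)=w_lZ_{a'}(F_l)$ with $\Im w_l\le-c_0$ and $|w_l|\le C$. Let $W=Z_a-\kappa Z_{a'}+(i\kappa/a)V$. By \eqref{E:trig} and \eqref{E:abelapplied},
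\begin{align*}
\Re W(E)&\ge Z_a(E)+\kappa\sum_lm_l\left(-\cos\gamma_l+a^{-1}(c_0\cos\gamma_l-C|\sin\gamma_l|)\right)\\
&\ge Z_a(E)-(1-c)\,\kappa\sum_l\frac{m_l}{\cos\gamma_l}\ \ge\ c\,Z_a(E).
\end{align*}
The polynomial defining $W$ is $u\cdot(x-ia)+(iau+v)(1+ix/a')$, which tends to $p$ as $a'\to\infty$. This proves the claim.

By Lemma \ref{L:segment}(1), the segment from $Z_a$ to $Z\boxtimes p$ lifts to a path starting at $\sigma_a$. We define $\sigma\boxtimes p$ to be its endpoint. The constants $c_0$ and $C$ can be chosen locally uniformly in $p$, so the endpoint is continuous in $(\sigma,p,a)$. It is therefore independent of $a\gg0$. If $p=u\cdot(x-\tau)$, the segment lies in the family $(\sigma\boxtimes u)\boxtimes(x-\tau')$. So the definition extends that of Step 1. The identities in (1) hold for products of linear polynomials, and hence in general by uniqueness of lifts.

\textbf{Step 3:} Property (2) for $k\in\{-1,0\}^N$.

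We may assume that $F$ is stable. The set of $p\in\cS_N$ for which (2) holds is closed. It is nonempty: the object \eqref{E:generators} is stable at $\tau=(-\frac12,\ldots,-\frac12)$, and hence at nearby $\tau\in\bH^N$. It is also open. Indeed, the stable factors of $F\boxtimes\cO(k)$ remain stable near $p$, and by Lemma \ref{L:average}(2) their central charges remain positive multiples of that of $F\boxtimes\cO(k)$.

\textbf{Step 4:} Property (3).

By uniqueness of lifts and (1), it suffices to treat $N=1$, $k=1$ and $p=x-\tau$. Write $\theta=\theta_p$, an increasing function with values in $(-1,0)$. Let $\sigma'$ be the image of $\sigma\boxtimes p(x+1)$ under $-\otimes\cO(1)$. It has the same central charge as $\sigma\boxtimes p$. Let $\cR$ be the glued slicing of Step 1 twisted by $\cO(1)$, so that $\cR(\phi)$ is generated by $F\boxtimes\cO[1]$ and $F\boxtimes\cO(1)$ for $F\in\cP(\phi)$. Step 3 and the triangle $\cO^2\to\cO(1)\to\cO(-1)[1]$ give
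\[
\sigma'-\cR\in[\theta(1),\theta(0)+1],\qquad(\sigma\boxtimes p)-\cR\in[\theta(0),\theta(0)+1].
\]
Thus $(\sigma\boxtimes p)-\sigma'\in[-1,1+\theta(0)-\theta(1)]$, and $\sigma'=\sigma\boxtimes p$ by Lemma \ref{L:improve}(2). This proves (3), and (2) follows for all $k$.

\textbf{Step 5:} Property (4).

Put $q=e^{-i\pi\alpha}p(x+k)$ and $p_t=(1-t)p+tq$ for $t\in[0,1]$. The argument of $q/p$ lies in $[0,\pi)$ on $\bD^N$. So $p_t$ has no zero there, and $\Im((q-p)/p_t)\ge0$. The path $Z\boxtimes p_t$ therefore lifts to a path $\sigma_t$ from $\sigma\boxtimes p$ to $(\sigma\boxtimes p(x+k))\langle-\alpha\rangle$. By Lemmas \ref{L:average}(1) and \ref{L:improve}(1), for $t'$ near $t$ we have $\sigma_{t'}-\sigma_t\ge0$ if $t'>t$ and $\sigma_{t'}-\sigma_t\le0$ if $t'<t$. Hence $\sigma_1-\sigma_0\ge0$, which by (3) says that $-\otimes\cO(k)$ has amplitude $\ge\alpha$. The upper bound is proved in the same way, with $\beta$ in place of $\alpha$.
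\end{proof}

\subsection{Products of projective spaces}

Let $\cU_N$ be the connected space of monic polynomials of degree $N$ in one variable with all roots in $\bH$. For $p\in\cU_N$ with roots $r_j$, and $k\in\bR$, put
\[
\theta_p(k)=\frac1\pi\sum_j\arg(k-r_j)\in(-N,0),\qquad
\eps(p)=\frac1\pi\max_{x\in\bD}\sum_j\arg\Big(1+\frac1{x-r_j}\Big).
\]
Each term of the last sum lies in $[0,\pi)$, and the sum is the branch of $\arg(p(x+1)/p(x))$ vanishing at $\infty$. We call $p$ \emph{$R$-large} if $\Im r_j\ge R$ for all $j$. The $R$-large polynomials form a connected set, and for $R\ge1$ they satisfy $\eps(p)\le N/R$.

\begin{prop}\label{P:projective}
There is a continuous family $\sigma_{q,p}\in\Stab(\bP^M\times\bP^N)$, indexed by $\cU_M\times\cU_N$ and compatible with exchanging the factors, whose central charge sends $\cO(k,l)$ to $q(k)p(l)$. Write $\sigma_p\in\Stab(\bP^N)$ for the case $M=0$. Then:
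\begin{enumerate}
\item $-\otimes\cO(0,k)$ carries $\sigma_{q,p(x+k)}$ to $\sigma_{q,p}$;
\item if $F$ is $\sigma_q$-semistable of phase $\phi$, then $F\boxtimes\cO(k)$ is $\sigma_{q,p}$-semistable of phase $\phi+\theta_p(k)$; and
\item if $\eps(p)<1$, then $-\otimes\cO(0,1)$ has amplitude in $[0,\eps(p)]$.
\end{enumerate}
\end{prop}

\begin{proof}
For a polynomial $p$ of degree at most $N$, let $\tilde p$ be the symmetric multi-affine polynomial with $\tilde p(x,\ldots,x)=p(x)$. The Grace--Walsh--Szeg\H{o} theorem \cite[\S3.4]{RS} states that if $\tilde p$ has a zero on $\bD^N$, then it has one on the diagonal of $\bD^N$. So $\tilde p\in\cS_N$ for $p\in\cU_N$. Let $\tilde\sigma$ be the product of the standard stability condition on a point with $\tilde q\tilde p$. Let $g:(\bP^1)^{M+N}\to\bP^M\times\bP^N$ be the quotient by $\mathfrak S_M\times\mathfrak S_N$.

By \cite[\S4]{Li26}, the kernel of $g^*g_*$ is filtered by structure sheaves of graphs of elements of this group, twisted by line bundles $\cO(k)$ with all $k_j\le0$. The group fixes $\tilde\sigma$. In the notation of \eqref{E:uw}, lowering $x_j$ by one multiplies the polynomial by $1-(x_j+w)^{-1}$, which has argument in $(-\pi,0]$. So these twists have amplitude $\le0$ by Proposition \ref{P:product}(4). Lemma \ref{L:induce}(2) now produces $\sigma_{q,p}$, and (1) and (2) follow from Proposition \ref{P:product}.

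Finally, apply the Grace--Walsh--Szeg\H{o} theorem to $p(x+1)-zp(x)$. It shows that every value $z$ of $\tilde p(x_1+1,\ldots,x_N+1)/\tilde p$ on $\bD^N$ is a value of $p(x+1)/p(x)$ on $\bD$. So (3) follows from Proposition \ref{P:product}(4).
\end{proof}

The path we need is given by shifts of the Hilbert polynomial of $\bP^N$:
\[
h_s(x)=\prod_{j=0}^{N-1}\left(x+j+\tfrac12-is\right)\in\cU_N,\qquad s>0.
\]
The polynomial $h_s$ is $s$-large. Moreover, the ratio $h_s(x+1)/h_s(x)$ telescopes to $1+N/(x+\frac12-is)$. Hence
\begin{equation}\label{E:mesh}
\eps(h_{s'})\le\eps(h_s)<1\quad\text{for all }s'\ge s>0.
\end{equation}

For $0\le j\le N$, define $B_j:\Db(\bP^M\times\bP^N)\to\Db(\bP^M)$ by $B_j(E)=\mathrm{pr}_{1*}(E\otimes\mathrm{pr}_2^*\Omega^j_{\bP^N}(j))$. By Beilinson's theorem, the functors $F\mapsto F\boxtimes\cO(-j)[j]$, for $j=N,\ldots,0$, give a semiorthogonal decomposition whose projections are the $B_j$.

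\begin{lem}\label{L:wall}
For every $\delta>0$ there is $s>0$ such that, for all $q\in\cU_M$, the following hold with respect to $\sigma_{q,h_s}$ and $\sigma_q$.
\begin{enumerate}
\item Each $B_j$ has amplitude in $[-\delta,\delta]$.
\item If all $B_j(E)$ have phases in $[\alpha,\beta]$, then $E$ has phases in $[\alpha-\delta,\beta+\delta]$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j>k$, the space $\Hom(F\boxtimes\cO(-j)[j],G\boxtimes\cO(-k)[k])$ is a sum of copies of $\Hom(F[j-k],G)$. So $(\sigma_q,\ldots,\sigma_q)$ is gluable, and both claims hold with $\delta=0$ for the glued slicing $\cR$. As $s\to0$ we have $\theta_{h_s}(-j)\to-j$ for $0\le j\le N$. By Proposition \ref{P:projective}(2), $d(\cR,\sigma_{q,h_s})\le\delta$ for small $s$, independently of $q$.
\end{proof}

\begin{lem}\label{L:points}
For $p\in\cU_N$, the $\sigma_p$-semistable objects of phase $0$ with the class of a point are exactly the skyscraper sheaves, and they are stable.
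\end{lem}

\begin{proof}
For any $k$, the Koszul complex builds $\cO_x$ from the objects $\cO(k-j)[j]$ with $0\le j\le N$. These have phases $\theta_p(k-j)+j$. Letting $k\to+\infty$ gives $\phi^-(\cO_x)\ge0$, and letting $k\to-\infty$ gives $\phi^+(\cO_x)\le0$.

Conversely, let $E$ be semistable of phase $0$ with the class of a point, and let $E_l$ be its stable factors. Apply Lemma \ref{L:average}(2) with $k=(\infty,\ldots,\infty)$ to their pullbacks to $(\bP^1)^N$. It shows that each $[E_l]$ is a positive multiple of $[\cO_x]$. Since $\chi(E)=1$, the object $E$ is stable. So the set of $p$ for which $E$ is semistable of phase $0$ is open as well as closed, and equals $\cU_N$. By Proposition \ref{P:projective}(1), every twist $E(k)$ is then $\sigma_{h_s}$-semistable of phase $0$. By Lemma \ref{L:wall}(1) with $M=0$, each $R\Gamma(E(k))$ is concentrated in degree $0$. Thus $E$ is a sheaf with Hilbert polynomial $1$.
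\end{proof}

\section{The distinguished component}

\subsection{Large volume}

\begin{lem}\label{L:tensor}
Let $g:X\to S$ be a morphism of smooth projective varieties, $A$ an ample line bundle on $S$, and $\cG$ a coherent sheaf on $S$. There is a constant $C$ with the following property. Suppose $-\otimes g^*A$ has amplitude in $[0,\eps]$ for a slicing of $\Db(X)$. Then $-\otimes g^*\cG$ has
\begin{enumerate}
\item amplitude $\ge-C\eps$;
\item amplitude in $[-C\eps,C\eps]$, if $\cG$ is locally free; and
\item amplitude $\ge0$, if $\cG$ is the structure sheaf of a closed subscheme and $C\eps\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
Resolve $\cG$ by sums of powers of $A^{-1}$, and discard the terms in degrees below $-\dim S$. Ext groups between coherent sheaves vanish above degree $\dim S$, so $\cG$ is a direct summand of the resulting finite complex. This gives (1). For (2), apply (1) to $\cG^\vee$ and use adjunction. For (3), apply (1) to the ideal sheaf $\mathcal I$ and use the triangle $\cO_S\to\cG\to\mathcal I[1]$.
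\end{proof}

Let $X\subset\bP^N$ be smooth. By Proposition \ref{P:projective}(3) and Lemma \ref{L:tensor}(3), there is $R$ such that $\sigma_p$ restricts to $X$ for all $R$-large $p$.

\begin{defn}
We call these $\sigma_p|_X$ the \emph{large volume stability conditions} of the embedding.
\end{defn}

They form a connected family, and they are geometric by Lemma \ref{L:points}. Let $H$ be the hyperplane class. For $p=\prod_{j=1}^N(x+j-\tau)$ with $\Im\tau\gg0$, Riemann--Roch shows that the central charge is $N!\int_Xe^{-\tau H}\ch(E)\td(X)$.

\begin{rem}
For $p=(x-\tau)^N$ we recover Li's stability conditions, up to the $\bC$-action. Indeed, these descend from a family on $(\bP^1)^N$ which is continuous in $\tau$, and in which line bundles are semistable with the phases of Proposition \ref{P:product}(2), up to normalization \cite[\S\S4--5]{LLL}. For $\tau$ near $-\frac12$ that family is thus close to the slicing generated by \eqref{E:generators}. It agrees with ours by Lemma \ref{L:improve}(2) and uniqueness of lifts. We do not use this comparison.
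\end{rem}

\subsection{Linear contractions}

\begin{defn}\label{D:linear}
A morphism $f:X\to Y$ of projective varieties, with $X$ smooth, is a \emph{linear contraction} if there is an $f$-very ample line bundle $L$ such that
\begin{equation}\label{E:linear}
Rf_*\cO_X=\cO_Y\qquad\text{and}\qquad R^mf_*L^{-l}=0\quad\text{for all }m\ge l\ge1.
\end{equation}
\end{defn}

After twisting by an ample line bundle from $Y$, we may and do assume that $L$ is very ample on $X$.

\begin{ex}
Isomorphisms and projective bundles are linear contractions. So is the blowup of a smooth variety along a smooth center of codimension $n+1$, with $L=\cO(-D)$ for the exceptional divisor $D$. Indeed, $\cO(lD)$ is an iterated extension of $\cO_X$ and the sheaves $\cO_D(kD)$ for $1\le k\le l$. The pushforward of $\cO_D(kD)$ vanishes for $k\le n$ and lies in degree $n$ otherwise.

Next, let $\cE\to\cF$ be a map of vector bundles on a smooth $Y$, with $\rk\cE<\rk\cF$. Suppose the projectivization $X\subset\bP(\cF)$ of its cokernel is a smooth variety of codimension $\rk\cE$. Then $\cO_X(-l)$ is built from the objects $\wedge^j\cE(-l-j)[j]$, and \eqref{E:linear} follows. This covers the Abel--Jacobi maps mentioned in the introduction.
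\end{ex}

The next lemma is where \eqref{E:mesh} is used.

\begin{lem}\label{L:restrict}
Let $X\subset\bP^M\times\bP^N$ be a smooth subvariety and $f:X\to Y\subset\bP^M$ the projection onto its image. Suppose \eqref{E:linear} holds for $L=\cO(0,1)|_X$. For every $s>0$ there is $R$ such that $\sigma_{q,h_{s'}}$ restricts to $X$ for all $s'\ge s$ and all $R$-large $q$.
\end{lem}

\begin{proof}
The sheaf $\cO_X$ is an iterated extension of the objects $\cG_j\boxtimes\cO(-j)[j]$, where $\cG_j=B_j(\cO_X)$. We have $\cG_0=\cO_Y$. For $j\ge1$, the Koszul complex builds $\Omega^j(j)$ from the objects $\cO(-l)[l-1]$ with $l\ge1$. So $\cG_j$ is a sheaf by \eqref{E:linear}.

Apply Lemma \ref{L:tensor} to the projection to $\bP^M$. Tensoring with $\cG_0\boxtimes\cO$ has amplitude $\ge0$ once $\eps(q)$ is small. For $j\ge1$, tensoring with $\cG_j\boxtimes\cO(-j)[j]$ has amplitude at least
\[
j(1-\eps(h_{s'}))-C\eps(q)\ge1-\eps(h_s)-C\eps(q).
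\]
By \eqref{E:mesh} this is positive for $R\gg0$.
\end{proof}

\begin{prop}\label{P:path}
Let $f:X\to Y$ be a linear contraction. Choose embeddings $Y\subset\bP^M$ and $X\subset\bP^N$ with $\cO(1)|_X=L$, and regard $X$ as a subvariety of $\bP^M\times\bP^N$. For every $s>0$ there is $R$ such that, for all $R$-large $q$, the restriction $\sigma_{q,h_s}|_X$ exists and lies in the same component as the large volume stability conditions of $X\subset\bP^N$.
\end{prop}

\begin{proof}
We exhibit three connected sets of pairs $(q,p)$ for which $\sigma_{q,p}$ restricts to $X$. The first consists of all pairs of $R_0$-large polynomials, for $R_0\gg0$; here we use Lemma \ref{L:tensor}(3) with $A=\cO(1,1)$. The second consists of the pairs $(q,h_{s'})$ of Lemma \ref{L:restrict}.

For the third, exchange the two factors. The projection to $\bP^N$ is an isomorphism onto its image, so \eqref{E:linear} holds trivially. Let $s_1$ be given by Lemma \ref{L:wall} for the factor $\bP^M$ and $\delta=\frac18$. Lemma \ref{L:restrict} gives the pairs $(h_{s'},p)$, with $h_{s'}\in\cU_M$, $s'\ge s_1$, and $p$ being $R_1$-large.

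The second and third sets both meet the first. So all the restrictions lie in one component. By Lemma \ref{L:wall}(1) for $B_0$, we have $d(\sigma_{h_{s_1},p}|_X,\sigma_p|_X)\le\frac18$. Now apply Lemma \ref{L:segment}(2).
\end{proof}

\begin{thm}\label{T:component}
For every smooth projective variety $X$, the large volume stability conditions of all projective embeddings of $X$ lie in a single connected component $\Sd(X)$ of $\Stab(X)$. It is preserved by automorphisms and by tensoring with line bundles.
\end{thm}

\begin{proof}
Given embeddings in $\bP^M$ and $\bP^N$, apply Proposition \ref{P:path} to the identity of $X$. For small $s$, Lemma \ref{L:wall}(1) gives $d(\sigma_{q,h_s}|_X,\sigma_q|_X)\le\frac18$. The first claim follows from Lemma \ref{L:segment}(2), and it implies invariance under automorphisms. If $L$ is very ample, embed $X$ using $L$. Then $-\otimes L$ moves $\sigma_p|_X$ by a distance of at most $\eps(p)$, so it preserves $\Sd(X)$ by the same lemma. Such line bundles generate the Picard group.
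\end{proof}

\section{Comparison with glued stability conditions}

\subsection{Rotating a heavy factor}

Let $\cC=\langle\cA,\cB\rangle$, and let $\Psi:\cC\to\cB$ be the right adjoint of the inclusion, so that $\cA=\ker\Psi$. Write $\Psi_*$ for the right adjoint of $\Psi$, and $\iota^*,\iota^!$ for the left and right adjoints of the inclusion $\iota:\cA\to\cC$. These functors form a recollement. We use the gluing theorem \cite[Thm.~1.4.10]{BBD}: given t-structures on $\cA$ and $\cB$, there is a t-structure on $\cC$ with
\[
\cC^{\le0}=\{E:\Psi E\in\cB^{\le0},\ \iota^*E\in\cA^{\le0}\},\qquad
\cC^{\ge0}=\{E:\Psi E\in\cB^{\ge0},\ \iota^!E\in\cA^{\ge0}\}.
\]

\begin{prop}\label{P:rotation}
Let $\sigma\in\Stab(\cC)$ and $\sigma_\cB\in\Stab(\cB)$, and suppose that $\Psi$ has amplitude in $[-\frac18,\frac18]$. Then $\cA$ is closed under taking HN factors, so that $\sigma$ induces $\sigma_\cA\in\Stab(\cA)$. Moreover, $\sigma\in\langle\Sigma_\cA,\Sigma_\cB\rangle$, where $\Sigma_\cA$ and $\Sigma_\cB$ are the components containing $\sigma_\cA$ and $\sigma_\cB$.
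\end{prop}

\begin{proof}
Write $\cP$ for the slicing of $\sigma$. Let $F\to E\to G$ be a triangle with $E\in\cA$, $F\in\cP(>\phi)$ and $G\in\cP(\le\phi)$. Then $\Psi F\cong\Psi G[-1]$ has phases greater than $\phi-\frac18$ and at most $\phi-\frac78$, so it vanishes. This proves the first claim. Write $\sigma_\cA=(Z_\cA,\cP_\cA)$, and for $t\in\bR$ write $\sigma_\cB\langle t\rangle=(e^{i\pi t}Z_\cB,\cQ_t)$.

\textbf{Step 1:} The following categories form a slicing:
\[
\cR_t(\phi)=\{E:\ \Psi E\in\cQ_t(\phi),\ \iota^*E\in\cP_\cA(\ge\phi),\ \iota^!E\in\cP_\cA(\le\phi)\}.
\]

For each $\phi$, the gluing theorem gives two t-structures on $\cC$. We write them as orthogonal pairs $(\cC_{>\phi},\cC_{\le\phi})$ and $(\cC_{\ge\phi},\cC_{<\phi})$. Then $\cR_t(\phi)=\cC_{\ge\phi}\cap\cC_{\le\phi}$, so Hom vanishing holds. We construct HN filtrations by induction on the number of HN factors of $\Psi E$. If $\Psi E=0$, use the filtration for $\sigma_\cA$. Otherwise, let $\phi$ be the largest phase of $\Psi E$ for $\cQ_t$. Truncation filters $E$ with factors $E_+\in\cC_{>\phi}$, $E_0\in\cR_t(\phi)$ and $E_-\in\cC_{<\phi}$. Since $\Psi$ commutes with these truncations, $E_+$ lies in $\cP_\cA(>\phi)$, and $\Psi E_-$ has fewer HN factors than $\Psi E$. So $E_-$ has an HN filtration, and its phases are less than $\phi$ by Hom vanishing. This completes the induction.

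It follows that $\cR_t(\ge\phi)=\cC_{\ge\phi}$ and $\cR_t(\le\phi)=\cC_{\le\phi}$. In particular, $d(\cR_t,\cR_{t'})\le|t-t'|$. Since $\iota$ has amplitude $0$ for $\sigma$, the functor $\iota^*$ has amplitude $\ge0$ and $\iota^!$ has amplitude $\le0$. Together with the hypothesis on $\Psi$, this gives
\begin{equation}\label{E:close}
d(\cP,\cR_0)\le\tfrac18.
\end{equation}

\textbf{Step 2:} There is a constant $C$ such that, for all $t,\phi$ and all $F\in\cR_t(\phi)$,
\begin{equation}\label{E:defect}
m(\iota^*F)-\Re\big(e^{-i\pi\phi}Z_\cA(\iota^*F)\big)\le C\,m(\Psi F).
\end{equation}

There is a triangle $\iota^!F\to\iota^*F\to G$ with $G=\iota^*\Psi_*\Psi F$, and $m(G)\le C\,m(\Psi F)$ by Lemma \ref{L:bounded}. So it suffices to bound the left side of \eqref{E:defect} by $3m(G)$. After a rotation we may assume $\phi=0$. Take cohomology for the heart $\cP_\cA(0,1]$. Since $H^j(\iota^!F)=0$ for $j\le0$, the map $H^j(\iota^*F)\to H^j(G)$ is an isomorphism for $j<0$ and is injective for $j=0$. The part of $\iota^*F$ in positive degrees lies in $\cP_\cA(0)$ and contributes zero. The part in degree $j<0$ contributes at most $2m(H^jG)$.

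It remains to show that $m(T')-\Re Z_\cA(T')\le3m(T)$ for an inclusion $T'\subset T$ in the heart. Consider the convex region to the right of the HN polygon of $T$, cut off by a vertical line $\Re z=b$ with $b\gg0$. Its perimeter is $m(T)-\Re Z_\cA(T)+\Im Z_\cA(T)+2b$. It contains the central charges of all subobjects of $T$, and hence the corresponding region for $T'$. The inequality follows because perimeter is monotone for convex sets; compare \cite[\S4]{Bay}.

\textbf{Step 3:} Approximate central charges.

For $K\gg0$, put $Z_t=Z_\cA\circ\iota^*+Ke^{i\pi t}Z_\cB\circ\Psi$. For $F\in\cR_t(\phi)$, put $\mu(F)=m(\iota^*F)+Km(\Psi F)$. Then $|Z_t(F)|\le\mu(F)$, while $\Re(e^{-i\pi\phi}Z_t(F))\ge(1-C/K)\mu(F)$ by \eqref{E:defect}. So we can fix $K$ and $c$, independent of $t$ and $\phi$, such that every nonzero $F\in\cR_t(\phi)$ satisfies
\begin{equation}\label{E:approx}
|\arg(e^{-i\pi\phi}Z_t(F))|\le\tfrac\pi{16}\qquad\text{and}\qquad|Z_t(F)|\ge c\|F\|.
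\end{equation}

\textbf{Step 4:} For every $t$ there is $\tau_t\in\langle\Sigma_\cA,\Sigma_\cB\rangle$ with central charge $Z_t$ and $d(\tau_t,\cR_t)\le\frac1{16}$.

For $t\gg0$, glue $\sigma_\cA$ and $(\log K+i\pi t)\cdot\sigma_\cB$. The result has central charge $Z_t$. Both $\iota$ and $\Psi$ have amplitude $0$ for it, so its slicing is $\cR_t$ by the argument for \eqref{E:close}.

Now suppose $\tau_t$ exists, and let $E$ be $\tau_t$-semistable. Applying \eqref{E:approx} to the HN factors of $E$ for $\cR_t$ gives $|Z_t(E)|\ge c\cos(\frac\pi8)\|E\|$. So there is $\eta\in(0,\frac1{16})$, independent of $t$, such that $|Z_{t'}/Z_t-1|\le\frac12$ on $\tau_t$-semistable objects whenever $|t'-t|\le\eta$. Lemma \ref{L:segment}(1) gives $\tau_{t'}$ in the same component, with central charge $Z_{t'}$ and $d(\tau_t,\tau_{t'})\le\frac16$. Then $d(\tau_{t'},\cR_{t'})<\frac12$. By \eqref{E:approx} and Lemma \ref{L:improve}(1), this improves to $d(\tau_{t'},\cR_{t'})\le\frac1{16}$. Finitely many such steps reach any $t$.

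Finally, $d(\sigma,\tau_0)<\frac14$ by \eqref{E:close}, and we conclude by Lemma \ref{L:segment}(2).
\end{proof}

\begin{cor}\label{C:mutation}
The component $\langle\Sigma_1,\ldots,\Sigma_r\rangle$ does not change if the decomposition is mutated and the $\Sigma_j$ are transported by the mutation equivalences.
\end{cor}

\begin{proof}
By associativity, it suffices to compare $\cC=\langle\cB',\cA\rangle$ with $\cC=\langle\cA,\cB\rangle$. The mutation equivalence is $\Psi|_{\cB'}$. For a stability condition glued along $\langle\cB',\cA\rangle$, the functor $\Psi$ therefore has amplitude $0$, and Proposition \ref{P:rotation} applies.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{T:main}
Let $f:X\to Y$ be a linear contraction of smooth projective varieties.
\begin{enumerate}
\item There is a component $\Sigma\subset\Stab(\ker f_*)$ such that $\Sd(X)=\langle\Sigma,\Sd(Y)\rangle$ with respect to $\Db(X)=\langle\ker f_*,f^*\Db(Y)\rangle$.
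\item If $f$ is a projective bundle, then $\Sd(X)=\langle\Sd(Y),\ldots,\Sd(Y)\rangle$ with respect to \eqref{E:bundle}.
\item If $f$ is the blowup of a smooth subvariety $S$, then with respect to \eqref{E:blowup}
\[
\Sd(X)=\langle\Sd(S),\ldots,\Sd(S),\Sd(Y)\rangle.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Embed $X\subset\bP^M\times\bP^N$ as in Proposition \ref{P:path}. Fix $s$ as in Lemma \ref{L:wall} for $\delta=\frac18$. Let $q$ be $R$-large with $R\gg0$, and put $\eps=\eps(q)$. The constants below do not depend on $q$. By Proposition \ref{P:path}, $\sigma=\sigma_{q,h_s}|_X$ lies in $\Sd(X)$.

(1) On objects of $\Db(X)$, the functor $B_0$ is $f_*$ followed by the pushforward to $\bP^M$. So $f_*$ has amplitude in $[-\frac18,\frac18]$ with respect to $\sigma$ and $\sigma_q|_Y\in\Sd(Y)$. Proposition \ref{P:rotation} proves (1), with $\Sigma$ the component containing the stability condition $\sigma_\cA$ induced on $\cA=\ker f_*$.

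(3) Let $e:D\to X$ be the exceptional divisor and $\rho:D\to S$ the projection, with fibers $\bP^n$. For $1\le k\le n$, put
\[
\Phi_k(F)=e_*\rho^*F\otimes L^{-k}[k].
\]
This differs from the embedding of $\Db(S)_{-k}$ by a shift and a twist by a line bundle on $S$. Both preserve $\Sd(S)$. So by (1) it suffices to show that $\sigma_\cA\in\langle\Sd(S),\ldots,\Sd(S)\rangle$ with respect to $\Phi_n,\ldots,\Phi_1$. Equip $\Db(S)$ with $\sigma_S=\sigma_q|_S\in\Sd(S)$.

The fibers of $\rho$ are linear subspaces of $\bP^N$. On each of them, $\Omega^j_{\bP^N}(j)$ is a direct sum of bundles $\Omega^l_{\bP^n}(l)$. For $0\le k\le n$, the cohomology of $\Omega^l_{\bP^n}(l-k)$ is concentrated in degree $k$. Hence $\cV_{jk}=\rho_*(\Omega^j_{\bP^N}(j-k)|_D)[k]$ is a vector bundle on $S$, and $B_j(\Phi_kF)$ is the pushforward of $F\otimes\cV_{jk}$ to $\bP^M$. By Lemmas \ref{L:tensor}(2) and \ref{L:wall}(2),
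\begin{equation}\label{E:phik}
\Phi_k\text{ has amplitude in }[-\tfrac18-C\eps,\tfrac18+C\eps].
\end{equation}

Now let $k>l$. For any object $E$ on $D$ there is a triangle $E(-D)[1]\to e^*e_*E\to E$. It shows that $\Hom(\Phi_kF,\Phi_lG)$ vanishes as soon as the following two groups do:
\begin{equation}\label{E:homs}
\Hom\big(F[k-l],G\otimes\rho_*(L^{k-l}|_D)\big),\qquad
\Hom\big(F[k-l+1],G\otimes\rho_*(L^{k-l}(D)|_D)\big).
\end{equation}
Both line bundles have nonnegative degree on the fibers of $\rho$, so both pushforwards are vector bundles. Suppose $F$ and $G$ are semistable. After enlarging $C$, Lemma \ref{L:tensor}(2) shows that the groups vanish when $\phi(G)+C\eps<\phi(F)+1$. Therefore the stability conditions $\sigma_S\langle-kC\eps\rangle$ on the images of the $\Phi_k$ form a gluable tuple. By \eqref{E:phik}, the glued stability condition is within distance $\frac18+(n+1)C\eps$ of $\sigma_\cA$. This is less than $\frac14$ for $R\gg0$, and Lemma \ref{L:segment}(2) proves (3).

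(2) Repeat the proof of (3) with $D=X$, $S=Y$ and $0\le k\le n$, and with $\sigma$ in place of $\sigma_\cA$. Only the first group in \eqref{E:homs} occurs.
\end{proof}

\subsection{Flips}

Consider a standard flip of smooth projective varieties, given by small contractions $f_\pm:X_\pm\to Y$ to a normal projective variety. We assume that the exceptional locus of $f_+$ is a $\bP^n$-bundle, $n\ge1$, over a smooth base, and that its normal bundle restricts to $\cO(-1)^{2}$ on the fibers. The base may be disconnected. The exceptional locus of $f_-$ is then a $\bP^1$-bundle with fiberwise normal bundle $\cO(-1)^{n+1}$. Let $r_\pm:\widetilde X\to X_\pm$ be the common blowup, with exceptional divisor $D$. The functor $\Phi=r_{+*}r_-^*:\Db(X_-)\to\Db(X_+)$ is fully faithful \cite{BO,BFR}. Let $\Psi$ be its right adjoint.

\begin{thm}\label{T:flip}
Suppose that $X_+$ has a line bundle $L_+$ restricting to $\cO(1)$ on the contracted projective spaces. Then $\Sd(X_+)=\langle\Sigma,\Sd(X_-)\rangle$ with respect to $\Db(X_+)=\langle\ker\Psi,\Phi\Db(X_-)\rangle$, for some component $\Sigma\subset\Stab(\ker\Psi)$.
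\end{thm}

By Kawamata's classification \cite{Kaw}, every flip of a smooth projective fourfold is of this form, with $n=2$ and $L_+=\omega_{X_+}^{-1}$.

\begin{proof}
The line bundle $r_+^*L_+^{-1}(-D)$ descends to a line bundle $L_-$ on $X_-$, of degree one on the contracted curves. We have $\Phi(\cO)=\cO$. Since $r_{+*}\cO(D)=\cO$, we also have $\Phi(L_-^{-1})=L_+$.

The conormal bundle of each contracted projective space in $X_\pm$ is a sum of copies of $\cO$ and $\cO(1)$. The theorem on formal functions then shows that the fibers of $f_\pm$ are reduced, that $L_\pm$ is $f_\pm$-very ample, and that \eqref{E:linear} holds. Choose $Y\subset\bP^M$, and write $(a)$ for the twist by the pullback of $\cO_{\bP^M}(a)$. Replace $L_\pm$ by very ample twists, so that now $\Phi(L_-^{-1})=L_+(-b)$ for some $b$. Proposition \ref{P:path} gives $\sigma_\pm\in\Sd(X_\pm)$ to which Lemma \ref{L:wall} applies with $\delta=\frac1{32}$. We use the same $R$-large polynomial $q$ on both sides, and put $\eps=\eps(q)$.

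For a vector bundle $\cV$ on $X_-$, define $H_\cV:\Db(X_+)\to\Db(\bP^M)$ by $H_\cV(E)=f_{-*}(\cV^\vee\otimes\Psi E)$. Let $T=\cO\oplus L_-^{-1}$. By adjunction,
\[
H_T(E)=f_{+*}E\oplus f_{+*}(E\otimes L_+^{-1})(b)=B_0(E)\oplus B_N(E)(b).
\]
So $H_T$ has amplitude in $[-\delta-C\eps,\delta+C\eps]$. We claim that the same holds for $H_\cV$, with a larger $C$, if $\cV$ is a sum of copies of $\cO$ and $\cO(-1)$ on each contracted curve.

Such a bundle has $R^1f_{-*}\cV=0$. For any coherent sheaf $\cG$ with $R^1f_{-*}\cG=0$, the sheaf $\cG\otimes L_-$ is relatively $0$-regular, and hence relatively globally generated. So there is a surjection $T(-a)^m\to\cG$ which remains surjective after applying $R^0f_{-*}$. Its kernel again has vanishing $R^1f_{-*}$. Iterating, and truncating as in Lemma \ref{L:tensor}, we find that $\cV$ is a summand of a finite complex of sums of twists of $T$ in degrees $\le0$. This gives the upper bound. The bundle $\cV^\vee\otimes L_-^{-1}$ satisfies the same hypothesis, and $T^\vee\otimes L_-^{-1}=T$. Dualizing, $\cV$ is also a summand of such a complex in degrees $\ge0$. This gives the lower bound.

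On $X_-$ we have $B_j(\Psi E\otimes L_-)=H_\cV(E)$ for $\cV=(\Omega^j(j)\otimes L_-)^\vee$, and the claim applies to this bundle. By Lemma \ref{L:wall}(2), the functor $\Psi(-)\otimes L_-$ has amplitude in $[-2\delta-C\eps,2\delta+C\eps]$ with respect to $\sigma_+$ and $\sigma_-$. For $R\gg0$ this interval lies in $[-\frac18,\frac18]$. Since twisting by $L_-$ preserves $\Sd(X_-)$, Proposition \ref{P:rotation} finishes the proof.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{C:toda}
Let $X=X_0\to X_1\to\cdots\to X_m$ be a sequence of blowups of smooth projective varieties along smooth centers, and let $f_j:X\to X_j$ be the composites. There is a path in $\Sd(X)$ through points $\sigma_0,\ldots,\sigma_m$ with the following property. The $\sigma_j$-semistable objects of phase $0$ with the class of a point are exactly the objects $f_j^*\cO_y$ for $y\in X_j$, and all of them are stable.
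\end{cor}

\begin{proof}
By Theorem \ref{T:main} and associativity, $\Sd(X)=\langle\Sigma,\Sd(X_j)\rangle$ for a component $\Sigma\subset\Stab(\ker f_{j*})$. Let $\sigma_j$ be glued from a large volume stability condition on $X_j$ and a point of $\Sigma$ with sufficiently lowered phases. Both components of a $\sigma_j$-semistable object $E$ are zero or semistable of the same phase. The class of a point is pulled back from $X_j$. So if $E$ has this class, its component in $\ker f_{j*}$ has class zero and must vanish. The result now follows from Lemma \ref{L:points}, since $\Sd(X)$ is path connected.
\end{proof}

For $j=0$ and Li's stability conditions, the description of these objects is due to \cite{LLL}.

\begin{cor}\label{C:wonderful}
Consider the smallest class of varieties which contains the point, is closed under forming projective bundles, and is closed under blowing up smooth centers that belong to the class. For $X$ in this class, $\Sd(X)$ contains stability conditions glued from a full exceptional collection. This applies to smooth projective rational surfaces, to $\overline M_{0,n}$, and to the space $\cA_n$ of multiscaled lines.
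\end{cor}

\begin{proof}
The first claim follows from Theorem \ref{T:main} by induction. A rational surface is an iterated blowup of $\bP^2$ or of a Hirzebruch surface at points. By \cite{Kap} and \cite[\S4]{Rob}, the varieties $\overline M_{0,n}$ and $\cA_n$ are obtained from a projective space by blowing up strict transforms of linear subspaces in order of increasing dimension. Each center is an iterated blowup of the same kind of a smaller projective space. So these varieties lie in the class, by induction on the dimension.
\end{proof}

\appendix

\section{Deformation lemmas}\label{S:appendix}

The lemmas below use only \S2.1. The first is a variant of \cite[Lem.~6.4]{Bri}.

\begin{lem}\label{L:improve}
Let $\sigma=(Z,\cP)\in\Stab(\cC)$.
\begin{enumerate}
\item Let $\cR$ be a slicing with $d(\cP,\cR)<\frac12$, and let $[\alpha,\beta]\subset(-\frac12,\frac12)$. Suppose that $e^{-i\pi\psi}Z(F)$ has argument in $[\pi\alpha,\pi\beta]$ for all $\psi$ and all nonzero $F\in\cR(\psi)$. Then $\cP-\cR\in[\alpha,\beta]$.
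\item If $(Z,\cQ)\in\Stab(\cC)$ and $\cQ-\cP\in[-1,\beta]$ with $\beta<1$, then $\cQ=\cP$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $E\in\cP(\phi)$, let $F\in\cR(\psi)$ be its first HN factor for $\cR$, and let $G$ be the cone of $F\to E$. Then $G\in\cP(<\phi+1)$, so $F\in\cP(\le\phi)$. Also $F\in\cP(\psi-\frac12,\psi+\frac12)$. Considering the argument of $Z(F)$, we get $\psi+\alpha\le\phi$. Dually, the last HN factor has phase at least $\phi-\beta$. So $\cR-\cP\in[-\beta,-\alpha]$.

(2) Let $E$ be $\cP$-semistable; we may assume its phase is $0$. Consider the triangle $F\to E\to G$ with $F\in\cQ(0,\beta]$ and $G\in\cQ(\le0)$. Since $\cP-\cQ\in[-\beta,1]$, we have $G\in\cP(\le1)$, and hence $F\in\cP(-1,0]$. So $\Im Z(F)\le0$, which forces $F=0$. This shows that $\cQ-\cP\in[-1,0]$.

As $Z(E)$ is real, there is now a triangle $F'\to E\to G'$ with $F'\in\cQ(0)$ and $G'\in\cQ(-1)$. Then $F'\in\cP(\ge0)$, so $G'\in\cP(\ge0)$. Also $G'\in\cP(\le0)$. Thus $Z(G')$ is both $\ge0$ and $\le0$, so $G'=0$ and $E\in\cQ(0)$.
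\end{proof}

We need the effective form of the deformation theorem \cite[Thm.~1.2]{Bay}. Let $Q$ be a quadratic form on $\Kn(\cC)_\bR$ which is negative definite on $\ker Z$ and nonnegative on $\sigma$-semistable objects. Consider the set of central charges with $Q$-negative definite kernel, and let $U$ be its connected component containing $Z$. Then an open neighborhood of $\sigma$ is a covering space of $U$, and $Q$ is nonnegative on the semistable objects at every point of this neighborhood.

Fix a pencil of central charges $Z_\lambda=Z_0+\lambda W$, $\lambda\in\bC$. We say that an open disc $\Delta\subset\bC$ is \emph{free} for $\sigma$ if $Z_\lambda(E)\ne0$ for all $\lambda\in\Delta$ and all $\sigma$-semistable $E$.

\begin{lem}\label{L:disc}
Let $\Delta\subset\bC$ be an open disc.
\begin{enumerate}
\item Suppose $\sigma$ has central charge $Z_{\lambda_0}$ with $\lambda_0\in\Delta$, and $\Delta$ is free for $\sigma$. Then the pencil lifts over $\Delta$ to a family $\sigma_\lambda$ through $\sigma$, and $\Delta$ is free for every $\sigma_\lambda$.
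\item If the pencil lifts to a continuous family $\sigma_\lambda$ over $\Delta$, then $\Delta$ is free for every $\sigma_\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We may assume that $\Delta$ is the unit disc. Freeness then means that $Q_0=|Z_0|^2-|W|^2$ is nonnegative on semistable objects. By the support property, so is $Q_1=C|Z_{\lambda_0}|^2-\|\cdot\|^2$ for some $C$. For $|\lambda|\le r<1$, on $\ker Z_\lambda$ we have
\[
Q_0+\eta Q_1\le(r^2-1+4C\eta)|W|^2-\eta\|\cdot\|^2.
\]
This is negative definite for small $\eta>0$. So for $r\ge|\lambda_0|$ the pencil lifts over $|\lambda|\le r$, and $Q_0+\eta Q_1\ge0$ on all $\sigma_\lambda$-semistable objects. Let $\eta\to0$ and then $r\to1$.

(2) Fix $\lambda_0\in\Delta$. Consider the discs in $\Delta$ centered at $\lambda_0$ for the hyperbolic metric. By the support property the small ones are free for $\sigma_{\lambda_0}$. If $\Delta$ is not free, there is a largest free one, $\Delta_0$, and its closure lies in $\Delta$. Let $\zeta\in\partial\Delta_0$, and choose a small disc $\Delta_\zeta\subset\Delta$ around $\zeta$ which is free for $\sigma_\zeta$. Pick $\lambda\in\Delta_0\cap\Delta_\zeta$. By (1), both discs are free for $\sigma_\lambda$.

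Move the circle $\partial\Delta_0$ slightly, keeping its two intersection points with $\partial\Delta_\zeta$ fixed. This gives a disc $\Delta'\subset\Delta_0\cup\Delta_\zeta$ containing $\lambda_0$, $\lambda$ and $\zeta$. It is free for $\sigma_\lambda$, and hence for $\sigma_{\lambda_0}$ by (1). As $\zeta$ varies, these discs together with $\Delta_0$ cover a neighborhood of $\overline{\Delta}_0$. This contradicts the maximality of $\Delta_0$.
\end{proof}

\begin{lem}\label{L:segment}
Let $\sigma=(Z,\cP)\in\Stab(\cC)$.
\begin{enumerate}
\item Let $W$ be a central charge with $\Re(W/Z)\ge c>0$ on $\sigma$-semistable objects, and let $\pi\theta$ be the supremum of $|\arg(W/Z)|$ over these objects. Then $\theta<\frac12$, the segment from $Z$ to $W$ lifts to a path $\sigma_t$ starting at $\sigma$, and $d(\sigma,\sigma_t)\le\theta$.
\item Every $\tau\in\Stab(\cC)$ with $d(\sigma,\tau)<\frac14$ lies in the same component as $\sigma$.
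\end{enumerate}
\end{lem}

\begin{proof}
(1) The ratios $w=W(E)/Z(E)$ are bounded by the support property. So they lie in a closed disc in the open right half plane with $1$ in its interior, and $\theta<\frac12$. The function $(1-t)Z(E)+tW(E)$ vanishes only at $t=1/(1-w)$. The complement of the image of our closed disc under $w\mapsto1/(1-w)$ is an open disc containing $[0,1]$. So the segment lifts by Lemma \ref{L:disc}(1). By Lemma \ref{L:improve}(1), $d(\sigma,\sigma_t)<\frac12$ implies $d(\sigma,\sigma_t)\le\theta$. The bound follows by continuity.

(2) Let $W$ be the central charge of $\tau$, and put $\delta=d(\sigma,\tau)$. For a $\sigma$-semistable $E$ we have $|\arg(W(E)/Z(E))|\le\pi\delta$. Also $|W(E)|\ge\cos(\pi\delta)m_\tau(E)\ge c|Z(E)|$, by the support property of $\tau$. So (1) applies, and $d(\sigma_1,\tau)\le2\delta$. By Lemma \ref{L:improve}(2), $\sigma_1=\tau$.
\end{proof}

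\begin{lem}\label{L:abel}
Let $\sigma=(Z,\cP)$ and $\sigma'=(Z',\cP')$ satisfy $d(\sigma,\sigma')<\frac12$, and suppose that $\Re(Z/Z')\ge\kappa$ on $\sigma'$-semistable objects. Let $E\in\cP(0)$ have HN factors $F_1,\ldots,F_n$ for $\sigma'$, and write $Z'(F_l)=m_le^{i\gamma_l}$ with $|\gamma_l|<\pi/2$. Then
\[
\kappa\sum_l\frac{m_l}{\cos\gamma_l}\le Z(E).
\]
\end{lem}

\begin{proof}
Let $E_l$ be the step of the filtration with factors $F_1,\ldots,F_l$. Both $E_l$ and the cone of $E_l\to E$ lie in $\cP(-1,1)$. Hence $E_l\in\cP(-1,0]$, and $\Im Z(E_l)\le0$. The $\gamma_l$ are decreasing and $\Im Z(E)=0$, so summation by parts gives
\[
\sum_l\tan\gamma_l\cdot\Im Z(F_l)=\sum_{l<n}(\tan\gamma_l-\tan\gamma_{l+1})\Im Z(E_l)\le0.
\]
Therefore
\[
Z(E)\ge\sum_l\big(\Re Z(F_l)+\tan\gamma_l\cdot\Im Z(F_l)\big)=\sum_l\frac{\Re(e^{-i\gamma_l}Z(F_l))}{\cos\gamma_l}\ge\kappa\sum_l\frac{m_l}{\cos\gamma_l}.\qedhere
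\]
\end{proof}

\end{document}
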